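# Exact persistence asymptotics for Gaussian processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary Gaussian process stays above a fixed level on $[0,T]$ with probability $(C+o(1))e^{-\theta T}$, under a mild regularity condition on its spectral density. The correlations may change sign. In discrete time it suffices that $\sum |n\,r(n)|<\infty$ and $\sum r(n)\ne0$, and this moment condition is sharp. We deduce that fractional Brownian motion stays below $1$ up to time $T$ with probability $(C_H+o(1))T^{H-1}$ for every $H\in(0,1)$. The same method shows that a Gaussian Kac polynomial of even degree $n$ has no real zero with probability $(C+o(1))n^{-3/4}$.

## 1. Introduction

### 1.1 Previous results

**Stationary processes.** The problem of estimating $P(Y\ge\ell\text{ on }[0,T])$ goes back to Rice (1944) and Slepian (1962). The best general result is due to Feldheim, Feldheim and Mukherjee [8]. If the spectral density is positive and finite at the origin, and a logarithmic spectral moment is finite, the probability is $e^{-\theta T+o(T)}$.

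The prefactor was known in special cases, such as Markovian examples and the exactly solvable covariance $\operatorname{sech}(t/2)$ [11]. Feng and Muirhead [10] recently raised the problem of sharpening $o(T)$ to $o(1)$, which is needed to centre the largest gap between zeros. They describe it as very challenging.

**Fractional Brownian motion.** Let $p_H(T)=P(\sup_{[0,T]}B_H\le1)$. Molchan [12] proved that $p_H(T)=T^{H-1+o(1)}$. For $H<1/2$, Mönch [13] recently proved $p_H(T)\sim C_HT^{H-1}$ and constructed hard-wall limit laws, using a total positivity property specific to that range. For $H>1/2$ even the order of magnitude was open. The best bounds [3] were
$$cT^{H-1}(\log T)^{-1/(2H)}\le p_H(T)\le CT^{H-1}.$$

**Random polynomials.** Dembo, Poonen, Shao and Zeitouni [7] proved that a Kac polynomial of even degree $n$ has no real zero with probability $n^{-b+o(1)}$. The value $b=3/4$ follows from [14, 11].

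### 1.2 New results

Let $Y$ be a centred stationary Gaussian process on $\mathbb R$ with continuous paths and covariance $r(t)=\frac1{2\pi}\int e^{i\lambda t}\rho(\lambda)\,d\lambda$. Put $\|f\|_W=\sum_{k\in\mathbb Z}\sup_{[k,k+1]}|f|$ and
$$\varepsilon(L)=\inf_{f\in C^2}\Big\{\|\rho-f\|_W+L^{-2}\big(\|f\|_W+\|f''\|_W\big)\Big\},\qquad \delta(T)=\int_T^\infty\varepsilon(L)\,dL.$$
Our assumption is
$$\rho\text{ is continuous},\qquad\rho(0)>0,\qquad\delta(1)<\infty.\tag{A}$$
The density may vanish away from the origin. Let $\mathbb T$ be $\mathbb R$ or $\mathbb Z$. Time parameters tend to infinity in $\mathbb T$.

**Theorem 1.** *Assume (A). For every $\ell\in\mathbb R$ there are $\theta,C\in(0,\infty)$ such that*
$$P\big(Y\ge\ell\text{ on }[0,T]\cap\mathbb T\big)=Ce^{-\theta T}\big(1+O(\delta(T))\big).$$
*This applies in particular to:*

*(a) every centred stationary Gaussian sequence with $\sum_{n\in\mathbb Z} r(n)\neq0$ and $\sum|n\,r(n)|<\infty$;*

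*(b) every process on $\mathbb R$ such that $\int r\ne0$, $r\in C^2(0,\infty)$, $r''(t)=O(t^{\beta-2})$ as $t\downarrow0$ for some $\beta\in(0,1)$, and $\int_1^\infty t\,(|r|+|r'|+|r''|)\,dt<\infty$.*

*If the sum or integral stays finite with weight $n^2$ or $t^2$, then $\delta(T)=O(1/T)$.*

Call $a:\mathbb T\to[-\infty,\infty)$ an *end* if it is bounded above and, for some $c>0$, satisfies $a(t)=O(e^{-ct})$ as $t\to+\infty$ and $a(t)\le-c|t|$ for all sufficiently negative $t$. A *defect* is a bounded function $d:\mathbb T\to\mathbb R$ with bounded support.

**Theorem 2.** *Assume (A). There are numbers $V(a),U(d)\in(0,\infty)$, with $U(0)=1$, such that for all ends $a,b$ and defects $d$, as $x,y\to\infty$,*
$$P\big(Y(t)\ge\ell+a(t+x)+d(t)+b(y-t)\ \ \forall t\in\mathbb T\big)=V(a)U(d)V(b)\,e^{-\theta(x+y)}\big(1+O(\delta(x\wedge y))\big).$$
*Conditionally on this event with $d=0$, the processes*
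$$(Y(t-x))_{t:\,a(t)>-\infty},\qquad (Y(t))_{t\in\mathbb T},\qquad (Y(y-t))_{t:\,b(t)>-\infty}$$
*converge jointly, in finite-dimensional distributions, to three independent processes. The middle limit is stationary and does not depend on $a,b$.*

**Theorem 3.** *For every $H\in(0,1)$ there is $C_H\in(0,\infty)$ such that*
$$p_H(T)=C_HT^{H-1}\big(1+O(1/\log T)\big).$$
*Condition on $B_H\ge-1$ on $[0,T]$, and let $1\ll p\ll T$. Then the processes $(B_H(u))_{u>0}$, $(p^{-H}B_H(pu))_{u>0}$ and $(T^{-H}B_H(Tu))_{0<u\le1}$ converge jointly, in finite-dimensional distributions, to independent limits.*

*The same statements hold, with their own exponents, for all Riemann–Liouville processes and all iterated integrals of $B_H$.*

**Theorem 4.** *Let $f_n(x)=\sum_{k=0}^n\xi_kx^k$ with independent standard Gaussian $\xi_k$. There is $C\in(0,\infty)$ such that, for even $n$,*
$$P(f_n\text{ has no real zero})=Cn^{-3/4}\big(1+O(1/\log n)\big).$$

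The next corollary answers the question of [10] for rapidly decaying correlations.

**Corollary 5.** *Let $Y$ have $C^2$ paths, let $r$ decay faster than every power, and let $\int r\ne0$. Let $\mathcal L_R$ be the largest gap between consecutive zeros that starts in $[0,R]$. With $\theta,C$ from Theorem 1 for $\ell=0$ and $\mathbb T=\mathbb R$, the variable $\theta\mathcal L_R-\log(2C\theta R)$ converges in law to a standard Gumbel variable.*

**Corollary 6.** *Let $Z_n$ be a branching process with $Z_0=1$ whose offspring law at step $k$ is geometric on $\{0,1,\dots\}$ with mean $e^{B_H(k)-B_H(k-1)}$. Then $n^{1-H}P(Z_n>0)$ converges to a limit in $(0,\infty)$.*

For $H\geq1/2$ this probability was known up to logarithmic factors [2]. Finally, the moment condition in Theorem 1(a) is sharp.

**Proposition 7.** *Let $r(n)=\int_{[0,1)}x^{|n|}\nu(dx)$ for a finite measure $\nu\ne0$, and let $P_n=P(Y_1,\dots,Y_n\ge\ell)$. Then $P_n\asymp e^{-\theta n}$ for some $\theta$ if and only if $\sum_{n\ge1}n\,r(n)<\infty$.*

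We prove that the constants exist, but do not compute them.

### 1.3 The idea

Vatutin and Dyakonova [16] study a critical branching process in an i.i.d. environment, conditioned to survive until time $n$. They show that its path on a scale $p\ll n$ is asymptotically independent of its path on scale $n$. Thus a long conditioned stretch decouples its two ends. Their proof uses the Markov property and the known factorisation
$$P\big(\min_{k\le n}S_k\ge-x\big)\sim V(x)\,P\big(\min_{k\le n}S_k\ge0\big)$$
for the associated random walk.

Neither tool is available here, so we reverse the implication. We first prove the decoupling, in the form
$$P(A\cap M\cap B)\,P(A'\cap M\cap B')\approx P(A\cap M\cap B')\,P(A'\cap M\cap B).$$
Here $M$ is persistence on a long middle stretch, $A,A'$ are constraints on its left, and $B,B'$ are constraints on its right. This relation then forces exact asymptotics.

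To prove it we exchange pieces of two nearly optimal drifts. Combining drifts in this way comes from Borell's proof of the Prékopa–Leindler inequality [4]; see also [6].

Below, $c,C$ denote positive constants that may change from line to line, and $\|\cdot\|$ is a Hilbert norm.

## 2. An exchange inequality

Let $\xi$ be an isonormal Gaussian process on a real separable Hilbert space $\mathcal H$, and let $(g_i)_{i\in I}$ be vectors in $\mathcal H$. A *barrier* is a function $a:I\to[-\infty,\infty)$. Its *energy* is
$$\mathcal E(a)=\sup_{F\subset I\text{ finite}}-\log P\big(\xi(g_i)\ge a(i)\ \ \forall i\in F\big).$$
In our applications, path continuity makes $e^{-\mathcal E(a)}$ the probability that all the constraints hold. Inequalities between energies that hold uniformly on finite subsets pass to $I$ by monotone limits.

**Lemma 8.** *Let $I$ be finite.*

*(i) If $a(i)\le b(i)+\langle h,g_i\rangle$ for all $i$, then $\sqrt{2\mathcal E(a)}\le\sqrt{2\mathcal E(b)}+\|h\|$.*

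*(ii) Let $\sigma:I\to[-1,1]$ and $\epsilon>0$. Suppose that continuous maps $S,\Phi:\mathcal H\to\mathcal H$ satisfy, for all $w$ and $i$,*
$$|\langle Sw,g_i\rangle-\sigma(i)\langle w,g_i\rangle|\le\langle\Phi(w),g_i\rangle,\tag{1}$$
$$\|\Phi(w)\|^2\le\epsilon\big(\|w\|^2-\|Sw\|^2\big)+\epsilon^2\|w\|^2.\tag{2}$$
*Let $a=b$ on $\{|\sigma|<1\}$, and obtain $a',b'$ by exchanging the values of $a$ and $b$ on $\{\sigma=-1\}$. Then*
$$\mathcal E(a')+\mathcal E(b')\le(1+\epsilon)^2\big(\mathcal E(a)+\mathcal E(b)\big).$$
*The same holds with the two pairs interchanged.*

Part (i) is a known Cameron–Martin estimate; compare [1].

*Proof.* Let $B$ be a standard Brownian motion in the span of the $g_i$. Let $\varphi_a(x)=0$ if $\langle x,g_i\rangle\ge a(i)$ for all $i$, and $\varphi_a(x)=1$ otherwise. The Boué–Dupuis formula [5], valid for bounded Borel functionals, states that
$$\mathcal E_n(a):=-\log Ee^{-n\varphi_a(B_1)}=\inf_uE\Big[n\varphi_a\Big(B_1+\int_0^1u\Big)+\frac12\int_0^1\|u\|^2\Big].$$
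The infimum is over progressively measurable square-integrable drifts. We may allow $\mathcal H$-valued drifts, since projecting onto the span does not increase the cost. Also $\mathcal E_n(a)\uparrow\mathcal E(a)$.

(i) If $u$ has cost $J$ for $b$, then $u+h$ has cost at most $J+\|h\|\sqrt{2J}+\|h\|^2/2$ for $a$. Take the infimum and let $n\to\infty$.

(ii) Given drifts $u,v$, put $m=(u+v)/2$, $w=(u-v)/2$, and
$$u'=m+Sw+\Phi(w),\qquad v'=m-Sw+\Phi(w).$$
With $\chi=(1+\sigma(i))/2$, condition (1) gives
$$\langle u',g_i\rangle\ge\langle\chi u+(1-\chi)v,g_i\rangle,\qquad\langle v',g_i\rangle\ge\langle(1-\chi)u+\chi v,g_i\rangle.$$
So if $B_1+\int u$ respects $a$ and $B_1+\int v$ respects $b$, then $B_1+\int u'$ respects $a'$ and $B_1+\int v'$ respects $b'$. Hence $\varphi_{a'}+\varphi_{b'}\le2(\varphi_a+\varphi_b)$ at these four points.

Next, $\|m+\Phi\|^2\le(1+\epsilon)\|m\|^2+(1+\epsilon^{-1})\|\Phi\|^2$. Together with (2), this gives
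$$\|u'\|^2+\|v'\|^2=2\|m+\Phi(w)\|^2+2\|Sw\|^2\le(1+\epsilon)^2\big(\|u\|^2+\|v\|^2\big).$$
Therefore $\mathcal E_n(a')+\mathcal E_n(b')\le(1+\epsilon)^2(\mathcal E_{2n}(a)+\mathcal E_{2n}(b))$. Let $n\to\infty$. The last assertion holds because the exchange is an involution. ∎

**Lemma 9.** *Let $\|h\|\le e^{-cT}$ and $k(i)=\langle h,g_i\rangle\ge0$. Suppose that an event $A$ satisfies*
$$\{\xi(g_\cdot)\ge a+k\}\subset A\subset\{\xi(g_\cdot)\ge a-k\}$$
*outside an event of probability at most $e^{-T^2}$. If either $\mathcal E(a)$ or $-\log P(A)$ is $O(T)$, then $-\log P(A)=\mathcal E(a)+O(e^{-cT/2})$.*

*Proof.* In either case $\mathcal E(a-k)=O(T)$. Lemma 8(i) gives $\mathcal E(a)=O(T)$ and $\mathcal E(a\pm k)=\mathcal E(a)+O(\sqrt Te^{-cT})$. The exceptional probability is negligible compared with $e^{-O(T)}$. ∎

## 3. Splicing barriers of a stationary process

Assume (A). For $L\geq 1$ we have $L^{-2}\|\rho\|_W\le\varepsilon(L)\le\|\rho\|_W<\infty$. The function $\varepsilon$ is nonincreasing and $L^2\varepsilon(L)$ is nondecreasing.

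Take $\mathcal H=L^2(\mathbb R)$, and write $k(D)$ for the Fourier multiplier with symbol $k$. Let $\hat g=\sqrt\rho$ and $g_t=g(\cdot-t)$. We may take $Y(t)=\xi(g_t)$, and then $\langle w,g_t\rangle=(\sqrt\rho(D)w)(t)$. Put
$$\|f\|_*=\Big(\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|f|^2\Big)^{1/2}.$$

If $f$ has spectrum in $[j,j+1]$, the Sobolev inequality on unit intervals, applied to $e^{-ijt}f$, gives $\|f\|_*\le2\|f\|$. Splitting into unit frequency bands and using Cauchy–Schwarz, we obtain
$$\|k(D)w\|_*\le2\,\||k|^2\|_W^{1/2}\,\|w\|.\tag{3}$$

The next lemma uses only $\rho(0)>0$ and continuity, in the spirit of the spectral method of [9].

**Lemma 10.** *For each $f$ with $\|f\|_*<\infty$ there is $\Psi(f)\in\mathcal H$, depending continuously on $f$, with $\langle\Psi(f),g_t\rangle\ge|f(t)|$ for all $t$ and $\|\Psi(f)\|\le C\|f\|_*$.*

*Proof.* Choose $\kappa\in(0,1]$ with $\rho\ge c$ on $[-\kappa,\kappa]$. The function $k(t)=2(\sin(\kappa t/2)/(\kappa t/2))^2$ is nonnegative and at least $1$ on $[0,1]$. Its Fourier transform is bounded and supported in $[-\kappa,\kappa]$. Put $c_j=\sup_{[j,j+1]}|f|$, and let $\Psi(f)$ have Fourier transform $\hat k\rho^{-1/2}\sum_jc_je^{-ij\lambda}$. Then $\langle\Psi(f),g_t\rangle=\sum_jc_jk(t-j)\ge|f(t)|$. Parseval's identity gives the norm bound and the continuity. ∎

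With Lemma 8(i), this shows that for barriers of finite energy
$$\big|\sqrt{\mathcal E(a+f)}-\sqrt{\mathcal E(a)}\big|\le C\|f\|_*.\tag{4}$$

We also need a linear bound. For fixed $M,c>0$,
$$a\le M\text{ everywhere and }a(t)\le-c|t|\text{ for }|t|\ge MT\quad\Longrightarrow\quad\mathcal E(a)=O(T).\tag{5}$$
To see this, choose $M'$ with $P(\sup_{[0,1]}|Y|\le M')\ge1/2$. The Gaussian correlation inequality [15] gives $P(|Y|\le M'\text{ on }[-MT,MT])\ge e^{-CT}$. By the Borell–TIS inequality, the probability that $Y(t)<-c|t|$ for some $|t|\ge MT$ is at most $Ce^{-c'T^2}$. Now use (4) to raise the barrier from $-M'$ to $M$ on $[-MT,MT]$.

The main analytic step is to construct a contraction that acts on paths almost as multiplication by a cutoff. Its error must be controlled by the norm that it loses.

**Lemma 11.** *Let $L\ge1$. Let $\sigma:\mathbb R\to[-1,1]$ satisfy $\sigma+1\in C_c^\infty$,*
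$$\sigma'^2\le C_0L^{-2}(1-\sigma^2),\qquad\int|\sigma^{(k)}|\le C_kL^{1-k}\quad(k\ge1).$$
*Then there is a linear contraction $S$ of $\mathcal H$ such that*
$$\|\sqrt\rho(D)Sw-\sigma\sqrt\rho(D)w\|_*^2\le C\varepsilon(L)\big(\|w\|^2-\|Sw\|^2\big),$$
*where $C$ depends only on the constants $C_k$.*

*Proof.* **Step 1: a regularised square root.** Choose an even real $f$ that attains the infimum defining $\varepsilon(L)$ up to a factor $2$. Set
$$\mu=|\rho-f|+L^{-2}(|f|+|f''|),\qquad m(\lambda)=2\sum_k\frac{\sup_{[k-1,k+1]}\mu}{1+(\lambda-k)^2}.$$
Then $m$ is even and positive, and
$$m\ge\mu,\qquad\|m\|_W\le C\varepsilon(L),\qquad|m''|\le Cm,\qquad m(\lambda+\zeta)\le2(1+\zeta^2)m(\lambda).$$
The function $F=f+2m$ satisfies $\rho+m\le F\le\rho+3m$ and $F+|F''|\le CL^2m$.

We use the argument of Glaeser's inequality. For $|\zeta|\le1$ and a large constant $C$,
$$0\le F(\lambda+\zeta)\le F(\lambda)+\zeta F'(\lambda)+CL^2m(\lambda)\zeta^2.$$
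Taking $|\zeta|=(F/(CL^2m))^{1/2}\le1$, with the appropriate sign, gives $|F'|\le C'L\sqrt{mF}$. Hence $p=\sqrt F$ satisfies
$$|p'|\le CL\sqrt m,\qquad|p''|=\frac{|F''/2-p'^2|}{p}\le CL^2\frac mp.$$
The first bound, the growth bound on $m$, and $p\ge\sqrt m$ imply $p(\lambda)\le C(1+L|\zeta|)^2p(\lambda+\zeta)$ for all $\zeta$. Therefore
$$|p''(\lambda+\zeta)|\le CL^2(1+L|\zeta|)^4\,\frac{m(\lambda)}{p(\lambda)}.\tag{6}$$

**Step 2: the contraction.** Put $R=\sqrt\rho/p$ and $Q=\sqrt{1-R^2}$, so that $m\le p^2Q^2\le3m$. Define
$$S=R(D)\,\sigma\,R(D),\qquad v=R(D)w.$$
Then
$$\|w\|^2-\|Sw\|^2=\|Q(D)w\|^2+\|\sqrt{1-\sigma^2}\,v\|^2+\|Q(D)(\sigma v)\|^2.\tag{7}$$
Since $\sqrt\rho=pR$, the function to be estimated equals
$$[p(D),\sigma]v-(pQ)(D)\,Q(D)(\sigma v).$$
By (3), the second term has $\|\cdot\|_*$-norm at most $C\sqrt{\varepsilon(L)}\,\|Q(D)(\sigma v)\|$.

**Step 3: the commutator.** Write $\sigma(t)+1=\int s(\zeta)e^{i\zeta t}d\zeta$. The hypotheses give $|\zeta s(\zeta)|\le C_k'(1+L|\zeta|)^{-k}$ for every $k$. Since $p(D)(e^{i\zeta t}v)=e^{i\zeta t}p(D+\zeta)v$, we have
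$$[p(D),\sigma]v=-i\,p'(D)(\sigma'v)+\int s(\zeta)e^{i\zeta t}k_\zeta(D)v\,d\zeta,$$
where $k_\zeta(\lambda)=p(\lambda+\zeta)-p(\lambda)-\zeta p'(\lambda+\zeta)$. By (3),
$$\|p'(D)(\sigma'v)\|_*\le CL\sqrt{\varepsilon(L)}\,\|\sigma'v\|\le C\sqrt{\varepsilon(L)}\,\|\sqrt{1-\sigma^2}\,v\|.$$
By (6) and $m/p\le\sqrt m\,Q$,
$$|k_\zeta|\le C(L\zeta)^2(1+L|\zeta|)^4\sqrt m\,Q.$$
Also $R\le1$ and $\int|s(\zeta)|(L\zeta)^2(1+L|\zeta|)^4d\zeta\le C$. So by (3) the integral term has $\|\cdot\|_*$-norm at most $C\sqrt{\varepsilon(L)}\,\|Q(D)w\|$.

The three bounds obtained match the three terms of (7), which proves the lemma. ∎

**Proposition 12 (splicing).** *Let $a,b$ be barriers of finite energy that agree on an interval $J$ of length $L\ge1$. Obtain $a',b'$ by exchanging their parts to the right of $J$. Then*
$$|\mathcal E(a')+\mathcal E(b')-\mathcal E(a)-\mathcal E(b)|\le C\varepsilon(L)\big(\mathcal E(a)+\mathcal E(b)\big),$$
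*where $C$ depends only on $\rho$.*

*Proof.* Restrict to a finite set of times, and let $J=[t_0,t_0+L]$. Fix a smooth $\phi:\mathbb R\to[0,\pi]$ equal to $0$ on $(-\infty,0]$ and to $\pi$ on $[1,\infty)$. Take $\sigma(t)=\cos\phi((t-t_0)/L)$. Modify it by a mirror-image ramp down to $-1$, placed to the left of $J$ and of the finite set.

Lemma 11 applies, with constants independent of the finite set. Lemma 8(ii) then applies with
$$\Phi(w)=\Psi\big(\sqrt\rho(D)Sw-\sigma\sqrt\rho(D)w\big),\qquad\epsilon=C\varepsilon(L).$$
Since $\varepsilon$ is bounded, $(1+\epsilon)^2-1\le C\varepsilon(L)$. ∎

## 4. From splicing to asymptotics

Put $\eta(T)=T\varepsilon(T)$. Then $\eta(T)\ge c/T$ and $\sum_{k\ge0}\eta(2^kT)\le4\delta(T)$. Telescoping gives the following principle.

**(D)** If $|F(T')-F(T)|\le C\eta(T)$ whenever $T_0\le T\le T'\le2T$, then $|F(T')-F(T)|\le4C\delta(T)$ for all $T'\ge T\ge T_0$. In particular $F$ has a finite limit.

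**Lemma 13.** *Let $e\ge0$ be a function on the positive elements of $\mathbb T$. Suppose that for every $K$, all large $y$, and all $0\le x,x'\le Ky$,*
$$|e(x+y+x')+e(y)-e(x+y)-e(y+x')|\le C_K\eta(y).\tag{8}$$
*Then $e(T)=\theta T+c_0+O(\delta(T))$ for some $\theta\ge0$ and $c_0\in\mathbb R$.*

*Proof.* The function $\Delta(x,y)=e(x)+e(y)-e(x+y)$ is symmetric. Condition (8) says that $|\Delta(x,y+x')-\Delta(x,y)|\le C_K\eta(y)$. Changing one variable at a time and using (D), we get $\Delta(T,T)=c_0+O(\delta(T))$.

Thus $F=e-c_0$ satisfies $F(2T)-2F(T)=O(\delta(T))$. As in Hyers' stability argument, $\Lambda(T)=\lim_k2^{-k}F(2^kT)$ exists and $F(T)-\Lambda(T)=O(\delta(T))$.

For fixed $x\ge y$, the quantity $\Delta(2^ky,2^kx)=\Delta(2^ky,2^ky)+O(\eta(2^ky))$ is bounded in $k$. Hence $\Lambda$ is additive. It is also nonnegative, so $\Lambda(T)=\theta T$. ∎

### Proof of Theorem 1

Let $e(T)=-\log P(Y\ge\ell\text{ on }[0,T]\cap\mathbb T)$. By (5), $e(T)=O(T)$. Splice the barriers for the intervals $[-x,y]$ and $[0,y+x']$ along $[0,y]$. Proposition 12 gives (8), and Lemma 13 gives the asymptotic formula. Since $Y$ has a spectral density, it is ergodic. So $e(T)\to\infty$, and therefore $\theta>0$.

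It remains to verify (A) in the two listed cases.

*Case (a).* Let $\psi\in C_c^\infty$ be even and nonnegative, with $\psi(0)>0$ and $\sum_k\psi(\lambda+2\pi k)=1$. The sequence is the restriction to $\mathbb Z$ of the smooth process with $\rho=\psi\sum_nr(n)e^{-in\lambda}$. Taking $f=\psi\sum_{|n|\le L}r(n)e^{-in\lambda}$ gives
$$\varepsilon(L)\le C\sum_n|r(n)|\min\{1,(1+n^2)/L^2\}.$$

*Case (b).* Let $\kappa$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $h$ be $r\kappa$ or $t^2r\kappa$. For $t>0$ we have $|h'|\le Ct^{\beta-1}$ and $|h''|\le Ct^{\beta-2}$. In the formula
$$\hat h(\lambda)=-\frac2\lambda\int_0^\infty h'(t)\sin\lambda t\,dt,$$
split the integral at $1/|\lambda|$ and integrate the second part by parts. This gives $|\hat h(\lambda)|\le C(1+|\lambda|)^{-1-\beta}$.

For pieces $h$ of $r$ or $t^2r$ supported away from $0$, use $\|\hat h\|_W\le C\int(|h|+|h''|)$. Taking for $f$ the Fourier transform of $r\kappa(\cdot/L)$, we obtain
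$$\varepsilon(L)\le CL^{-2}+C\int_1^\infty\min\{1,t^2/L^2\}\,(|r|+|r'|+|r''|)\,dt.$$

In both cases, integration in $L$ gives (A). With the weight $n^2$ or $t^2$, the same estimates give
$$\|\rho\|_W+\|\rho''\|_W<\infty.\tag{9}$$
Then $\varepsilon(L)=O(L^{-2})$ and $\delta(T)=O(1/T)$. ∎

### Proof of Theorem 2

Write $\mathcal E_{x,y}(a,d,b)$ for the energy of the barrier in the theorem. It is $O(x+y)$ by (5). For $d=0$ it depends only on $T=x+y$, and we write it as $\mathcal E_T(a,b)$. By time reversal, $\mathcal E_T(a,b)=\mathcal E_T(b,a)$. Let $o$ be the end equal to $0$ for $t\ge0$ and to $-\infty$ for $t<0$. Then $\mathcal E_T(o,o)=e(T)$.

We will splice barriers of energy $O(T)$ along intervals of length at least $cT$, at distance at least $cT$ from both ends. The tails of the ends on and beyond such an interval have $\|\cdot\|_*$-norm $O(e^{-c'T})$. By (4), deleting or restoring these tails costs $O(\eta(T))$. So each such splice has total error $O(\eta(T))$.

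**The ends.** Place the left end at $0$ and splice along $[T/4,T/3]$. For $T\le T'\le2T$ we get
$$\mathcal E_T(a,o)+e(T')=\mathcal E_{T'}(a,o)+e(T)+O(\eta(T)),$$
$$\mathcal E_T(a,b)+e(T)=\mathcal E_T(a,o)+\mathcal E_T(o,b)+O(\eta(T)).$$
By (D), the first relation gives $\mathcal E_T(a,o)-e(T)=v(a)+O(\delta(T))$ for some finite $v(a)$. The second then gives
$$\mathcal E_T(a,b)=\theta T+c_0+v(a)+v(b)+O(\delta(T)).$$

**The defect.** Let $G(x,y)=\mathcal E_{x,y}(a,d,b)-\mathcal E_{x+y}(a,b)$. Suppose $x\le2y$ and $y\le y'\le2y$. Splice the barrier with data $(a,d,b;x,y)$ and the barrier with data $(a,0,b;x,y')$ along $[y/4,y/3]$. This gives
$$|G(x,y')-G(x,y)|\le C\eta(y).$$
The analogous bound holds in the first variable.

By (D), $G(x,x)=u(d)+O(\delta(x))$ for some finite $u(d)$. Applying (D) again in the larger variable gives $G(x,y)=u(d)+O(\delta(x\wedge y))$. At $x=y$, one splice on each side replaces $a$ and $b$ by $o$ and changes $G$ by $O(\eta(x))$. Hence $u(d)$ does not depend on $a,b$. The formula follows with $V=e^{-v-c_0/2}$ and $U=e^{-u}$.

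**Conditioned laws.** Require $Y$ to exceed the barrier by prescribed amounts at finitely many times, at fixed offsets from $-x$, $0$ and $y$. This replaces $(a,0,b)$ by some $(\tilde a,d,\tilde b)$. The conditional probability of this requirement therefore tends to
$$\frac{V(\tilde a)}{V(a)}\;U(d)\;\frac{V(\tilde b)}{V(b)}.$$
The barrier values at these times converge. So convergence and independence follow once each coordinate is tight.

Let $\Delta_z(x)$ be the increase in energy, for $y=x$, when the barrier is raised by a large amount $z$ at one such time. For $x\ge z$, (4) shows that all the energies involved are $O(x+z^2)$, uniformly in $z$. The splices above give
$$|\Delta_z(2x)-\Delta_z(x)|\le C\varepsilon(x)(x+z^2)\le C(1+z)\eta(x).$$
The Gaussian tail bound gives $\Delta_z(z)\ge z^2/(2r(0))-Cz$. Summing over $x=2^kz$, we find $\lim_x\Delta_z(x)\ge z^2/(2r(0))-C'z$. This proves tightness.

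Finally, replacing $(x,y)$ by $(x+s,y-s)$ shows that $U$ is translation invariant. So the middle limit is stationary. ∎

## 5. Proofs of Theorem 3 and Corollaries 5 and 6

**Proof of Theorem 3.** Let $X$ be a continuous centred $H$-self-similar Gaussian process. Its Lamperti transform $Y(t)=e^{-Ht}X(e^t)$ is stationary, and
$$\{X\ge-1\text{ on }[0,T]\}=\{Y(t)\ge-e^{-Ht}\ \ \forall t\le\log T\}.$$
The function $a(t)=-e^{-Ht}$ is an end. Apply Theorem 2 with $\ell=0$, $b=o$, $x=\log p$ and $y=\log(T/p)$, taking $p=\sqrt T$ for the asymptotic formula. By the symmetry $X\mapsto -X$, all the assertions follow once we check (9) and $\rho(0)>0$.

For $B_H$ and $t\ge0$,
$$r(t)=\tfrac12\big[e^{-Ht}+e^{Ht}\big(1-(1-e^{-t})^{2H}\big)\big]>0.$$
This function and its first two derivatives decay exponentially, and $r''(t)=O(t^{2H-2})$ at $0$. So case (b) above gives (9). Molchan's theorem [12] identifies $\theta=1-H$.

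For the Riemann–Liouville process $\int_0^t(t-s)^{H-1/2}dW_s$ with $H>0$, we have $\rho(\lambda)=|\mathrm B(\frac12+i\lambda,H+\frac12)|^2$, where $\mathrm B$ is the beta function. Stirling's formula in a strip and Cauchy's estimate give $|\rho|+|\rho''|\le C(1+|\lambda|)^{-1-2H}$.

Integrating an $H$-self-similar process divides $\rho$ by $(H+1)^2+\lambda^2$. This preserves (9), because $\|\rho'\|_W\le C(\|\rho\|_W+\|\rho''\|_W)$. ∎

**Proof of Corollary 5.** The derivative $r^{(4)}$ is bounded. By interpolation, $r'$ and $r''$ also decay faster than every power, so Theorem 1(b) applies. By (4), strict and weak inequalities give the same probability. Thus the probability $G(T)$ of having no zero in $[0,T]$ satisfies $G(T)\sim2Ce^{-\theta T}$.

Under our hypotheses, Feng and Muirhead [10] prove that $G$ is convex and differentiable, and that $-\log(-G'(\mathcal L_R))-\log R$ converges to a standard Gumbel variable. By convexity,
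$$\frac{G(T)-G(T+s)}s\le-G'(T)\le\frac{G(T-s)-G(T)}s.$$
Letting $T\to\infty$ and then $s\downarrow0$ gives $-G'(T)\sim2C\theta e^{-\theta T}$. Since $\mathcal L_R\to\infty$ in probability, the corollary follows. ∎

**Proof of Corollary 6.** Given the environment, the survival probability is $(\sum_{k=0}^ne^{-B_H(k)})^{-1}$. Let $G_0,G_1,\dots$ be independent standard Gumbel variables, independent of $B_H$. The Gumbel-max identity gives
$$P(Z_n>0)=P\big(B_H(k)\ge\gamma_k,\ 1\le k\le n\big),\qquad\gamma_k=G_k-G_0.$$
The variable $\Gamma=2+\sup_k|\gamma_k|k^{-H/2}$ has all moments.

Fix the sequence $\gamma$. Let $e_\gamma(T)$ be the energy of the constraints with $k\le e^T$. In Lamperti time they read $Y(\log k)\ge\gamma_kk^{-H}$. Let $T_0=C_1\log\Gamma$ with $C_1$ large, and let $T_0\le T\le T'\le2T$.

On $[T/4,T']$ the barrier values are $O(e^{-cT})$, and the points $\log k$ have spacing at most $Ce^{-T/4}$. Also $E(Y(t)-Y(s))^2\le C|t-s|^{2H}$. By Dudley's bound and Borell–TIS, the oscillation of $Y$ over every such spacing is at most $e^{-cT}$, except with probability $e^{-T^2}$. By Lemmas 9 and 10, we may replace the barrier by $0$ on the whole of $[T/4,T']$ at an exponentially small cost.

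Splicing along $[T/2,T]$ with the zero barrier on $[0,T']$ now gives
$$|(e_\gamma-e)(T')-(e_\gamma-e)(T)|\le C/T.$$
By (D), $e_\gamma-e$ converges. Hence $n^{1-H}e^{-e_\gamma(\log n)}$ has a limit in $(0,\infty)$.

For domination, lower $\gamma_k$ to $-\Gamma k^{H/2}$. All the energies being spliced are then at most $e(2T)$, so the constant $C$ does not depend on $\Gamma$. Thus $e_\gamma(T)-e(T)\ge-e(T_0)-C$ for all $T$, and $n^{1-H}e^{-e_\gamma(\log n)}\le\Gamma^{C}$. Dominated convergence finishes the proof. ∎

## 6. Proof of Theorem 4

Let $n(T)=2\lfloor e^T/2\rfloor$ and $e(T)=-\log P(f_{n(T)}\ge0\text{ on }\mathbb R)$. Multiple zeros have probability zero, so the probability of having no real zero is $2e^{-e(T)}$. By [7, 14, 11], $e(T)\sim3T/4$. Lemma 13 applies equally with $\varepsilon(L)=L^{-2}$, so it suffices to prove (8) with $\eta(y)=1/y$.

Fix $K$ and let $L$ be large. Take
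$$e^{-KL}\le h\le e^{-2L},\qquad e^{2L}\le N\le e^{KL},\qquad n=n(\log(N/h)).$$
Then $|nh-N|\le2h$. We will represent all these polynomials on one space, so that $h$ affects only one end of the system of constraints and $N$ only the other.

**Step 1: a common white noise.** Let $\mathcal H=L^2((0,\infty)\times\{0,1\}\times\{1,2\})$. The coordinates are a location $u$, a parity $j$ and a side. Put $k(u,j)=2\lfloor u/(2h)\rfloor+j$, so that $|hk-u|\le2h$.

Let $\xi_k^s$ be $(2h)^{-1/2}$ times the noise on the cell $\{k(u,j)=k\}$ of side $s$. Use the coefficients $\xi_k=\xi_k^1$ for $k\le n/2$, and $\xi_{n-k}=\xi_k^2$ for $k<n/2$.

Write $f^1=f_n$ and $f^2(x)=x^nf_n(1/x)$. Then $f_n\ge0$ on $\mathbb R$ if and only if
$$\sqrt{2h}\,f^s(\pm e^{-hz})=\xi(G_{s,\pm,z})\ge0\qquad\text{for both signs, }s=1,2,\ z\ge0.$$
The kernel $G$ equals $(\pm1)^je^{-zhk}$ on side $s$ and $(\pm1)^je^{-zh(n-k)}$ on the other side, restricted to the cells in use.

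Define $\tilde G$ to be $(\pm1)^j$ times the following function.

| Range of $z$ | On side $s$ | On the other side |
|---|---|---|
| inner: $z\ge e^L$ | $e^{-zhk(u,j)}$ | $0$ |
| middle: $e^{-L}<z<e^L$ | $e^{-zu}$ | $0$ |
| outer: $z\le e^{-L}$ | $e^{-zu}\mathbf 1_{u\le N/2}$ | $e^{-z(N-u)}\mathbf 1_{u\le N/2}$ |

Put $\bar z=\min\{\max\{z,1/N\},1/h\}$ and $g=\sqrt{\bar z}\,\tilde G$. Call $t=-\log\bar z$ the *position* of $g$. The inner vectors depend only on $h$ and have $t\le-L$. The outer vectors depend only on $N$ and have $t\ge L$. The middle vectors depend on neither. Let $\mathcal E(h,N)$ be the energy of the constraints $\xi(g)\ge0$.

**Step 2: localisation and majorants.** In all three ranges, $|g|\le C\sqrt{\bar z}\,e^{-\bar zu}$. With $A_i=\{e^i\le u<e^{i+1}\}$ for $i\in\mathbb Z$, this gives
$$\|g\mathbf 1_{A_i}\|\le Ce^{-|i-t|/2}.\tag{10}$$
The vectors $\psi_i=e^{-i/2}\mathbf 1_{A_{i-2}}\mathbf 1_{j=0}$ are orthogonal, and their norm does not depend on $i$. Moreover,
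$$\langle\psi_i,g\rangle\ge0\ \text{ always},\qquad\langle\psi_i,g\rangle\ge c\ \text{ if }t\in[i,i+1).\tag{11}$$
The first bound holds because every kernel is nonnegative where $j=0$. For the second, $\tilde G\ge e^{-1}$ on the part of the support of $\psi_i$ lying on side $s$. Indeed, if $z\le1/h$ then $zhk\le zu\le1$ and $u<N/2$ there. If $z>1/h$ then $k=0$ there.

**Step 3: approximation.** We claim that
$$E\sup_z\sqrt{\bar z}\,|\xi(G-\tilde G)|\le Ce^{-L/2}.\tag{12}$$
For a $C^1$ curve $F_z$ in $\mathcal H$ we use the bound $E\sup_z|\xi(F_z)|\le\|F_{z_0}\|+\int\|\partial_zF_z\|\,dz$. Let $G^\circ$ be given by the outer formula for every $z$.

First let $z\le e^L$, so that $zh\le1$. On their common support, $G$ and $G^\circ$ have the form $\pm e^{-zv}$ and $\pm e^{-zv'}$ with the same sign, where $|v-v'|\le4h$ and $v,v'\ge u-2h$. Their supports differ only where $|u-N/2|\le3h$. Since $|\partial_v(ve^{-zv})|\le e^{-zv/2}$, we obtain
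$$\|G-G^\circ\|\big|_{z=0}\le C\sqrt h,\qquad\|\partial_z(G-G^\circ)\|\le Chz^{-1/2}+C\sqrt h\,Ne^{-zN/3}.$$
Hence $E\sup_{z\le e^L}|\xi(G-G^\circ)|\le Ce^{-L}$. In this range $\sqrt{\bar z}\le e^{L/2}$.

Next, the difference between $G^\circ$ and the middle formula tends to $0$ as $z\to\infty$. Its $z$-derivative has norm at most $Cz^{-3/2}e^{-zN/4}$. The integral of this bound over $z\ge e^{-L}$ is at most $Ce^{L/2}\exp(-e^L/4)$.

Finally, in the inner range the error involves only powers $x^k$ with $k\ge n/2$. Summing absolute values bounds its expected supremum by $Ch^{-1}\exp(-e^LN/3)$. This proves (12).

By Borell–TIS, the supremum in (12) exceeds $e^{-L/4}$ with probability at most $2\exp(-ce^{L/2})$. The positions lie in an interval of length $O(L)$. So by (11) there is a vector of norm $O(\sqrt Le^{-L/4})$ whose inner product with every $g$ is at least $e^{-L/4}$. Lemma 9 gives
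$$\mathcal E(h,N)=e(\log(N/h))+O(e^{-cL}).\tag{13}$$
In particular $\mathcal E(h,N)=O(L)$.

**Step 4: exchange.** Take two pairs $(h,N)$ and $(h',N')$. As index set, use the disjoint union of the two inner families, the common middle family, and the two outer families. Each pair defines a barrier equal to $0$ on its own constraints and to $-\infty$ on the others.

Let $\sigma(t)=\cos\phi((t+L)/(2L))$, evaluated at the position of each vector, and let $Sw=\sigma(\log u)\,w$. Taylor's formula gives
$$|\sigma(\tau)-\sigma(t)|\le CL^{-1}\sqrt{1-\sigma(\tau)^2}\,|\tau-t|+CL^{-2}|\tau-t|^2.$$
Put
$$w_i=L^{-1}\big\|\sqrt{1-\sigma(\log u)^2}\,w\mathbf 1_{A_i}\big\|+L^{-2}\|w\mathbf 1_{A_i}\|.$$
By (10),
$$|\langle Sw,g\rangle-\sigma(t)\langle w,g\rangle|\le C\sum_ie^{-|i-t|/4}w_i.$$
By (11), condition (1) holds for $\Phi(w)=C'\sum_l\big(\sum_ie^{-|i-l|/4}w_i\big)\psi_l$ with $C'$ large. Young's inequality gives
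$$\|\Phi(w)\|^2\le C\sum_iw_i^2\le CL^{-2}\big(\|w\|^2-\|Sw\|^2\big)+CL^{-4}\|w\|^2.$$
So Lemma 8(ii) applies with $\epsilon=CL^{-2}$, and
$$|\mathcal E(h,N)+\mathcal E(h',N')-\mathcal E(h,N')-\mathcal E(h',N)|\le C/L.$$
Take $L=y/4$, $h=e^{-2L}$, $h'=e^{-2L-x}$, $N=e^{2L}$ and $N'=e^{2L+x'}$. Since $K$ was arbitrary, (13) gives (8) with $\eta(y)=1/y$. ∎

## 7. Proof of Proposition 7

Sufficiency is Theorem 1(a). Conversely, suppose that $P_n\asymp e^{-\theta n}$. Since $r(n)\to0$, the sequence is ergodic, so $\theta>0$.

Let $\Gamma=(r(i+j-1))_{i,j\le n}$. Both $\Gamma$ and $(r(i-j))_{i,j\le n}-\Gamma$ are positive semidefinite. For $r(n)=x^{|n|}$ this is the Markov property of the Ornstein–Uhlenbeck process at time $1/2$, and the general case follows by integration. We can therefore realise
$$(Y_i)_{1\le i\le n}=\Gamma^{1/2}\zeta+Y',\qquad(Y_{1-i})_{1\le i\le n}=\Gamma^{1/2}\zeta+Y''.$$
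Here $\zeta$ is a standard Gaussian vector, $Y'$ and $Y''$ have the same law, and all three are independent.

Let $F(h)=\log P(Y_i+h_i\ge\ell,\ 1\le i\le n)$. This function is smooth and increasing, and it is concave by Prékopa's theorem. Put $\lambda=\nabla F(0)$ and $f(\zeta)=P(Y_1,\dots,Y_n\ge\ell\mid\zeta)/P_n$. Gaussian integration by parts gives $E[\zeta f]=\Gamma^{1/2}\lambda$. Jensen's inequality and the entropy inequality then give
$$\log\frac{P_{2n}}{P_n^2}=\log Ef^2\ge E[f\log f]\ge\tfrac12\|E[\zeta f]\|^2=\tfrac12\lambda^{\top}\Gamma\lambda.$$
So $\lambda^\top\Gamma\lambda$ is bounded in $n$.

Choose $M>0$ with $\log P(Y_0\ge\ell-M)\ge-\theta/2$. By concavity and Slepian's inequality,
$$M\sum_{i\le k}\lambda_i\ge F(M\mathbf 1_{[1,k]})-F(0)\ge-\frac{\theta k}2+\log\frac{P_{n-k}}{P_n}\ge\frac{\theta k}2-C.$$
Hence $\sum_{i\le k}\lambda_i\ge ck$ for $k_0\le k\le n$, with $c$ and $k_0$ independent of $n$. Summation by parts gives
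$$\lambda^\top\Gamma\lambda\ge\int\Big(\sum_i\lambda_ix^i\Big)^2\nu(dx)\ge c^2\int\Big((1-x)\sum_{k=k_0}^nkx^k\Big)^2\nu(dx).$$
Letting $n\to\infty$ shows that $\int x^{2k_0}(1-x)^{-2}\nu(dx)<\infty$. Therefore $\sum_{n\ge1}n\,r(n)=\int x(1-x)^{-2}\nu(dx)<\infty$. ∎
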